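# Hitting Topological Minors by Combing

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite family $\mathcal F$ of graphs, $\mathcal F$-TM-Deletion asks whether one can remove at most $k$ vertices from an $n$-vertex graph so that no member of $\mathcal F$ remains as a topological minor. We prove that, for every $\mathcal F$, the problem is solvable in time $2^{O(\mathrm{tw}\log \mathrm{tw})}\cdot n$ on graphs of treewidth $\mathrm{tw}$. This settles the case left open by Baste, Sau, and Thilikos, whose general bound was doubly exponential, and it is optimal under the Exponential Time Hypothesis. We also solve the problem on all graphs in time $2^{O(k^{c})}\cdot n^{c}$, where $c$ is an absolute constant. Both algorithms rest on one combinatorial result: every graph with $t$ boundary vertices can be replaced by one with $O(t)$ vertices and edges, without changing the small topological minors of any graph of which it is a part. The main tool is the linkage combing theorem of Golovach, Stamoulis, and Thilikos.

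## 1 Introduction

### 1.1 Hitting topological minors

A graph $H$ is a *topological minor* of $G$, written $H\le G$, if $G$ has a subgraph that is a subdivision of $H$. Fix a finite non-empty family $\mathcal F$ of graphs. In $\mathcal F$-TM-Deletion we are given a graph $G$ and an integer $k$. We look for a set $S$ of at most $k$ vertices such that $H\not\le G-S$ for all $H\in\mathcal F$. Vertex deletion to any minor-closed class is a special case.

For minors, two strong bounds are known for every $\mathcal F$. Baste, Sau, and Thilikos [2] obtained running time $2^{O(\mathrm{tw}\log\mathrm{tw})}\cdot n$. Sau, Stamoulis, and Thilikos [18] obtained $2^{\mathrm{poly}(k)}\cdot n^{O(1)}$.

To our knowledge, both bounds have remained open for topological minors.

- In terms of treewidth, the general bound is $2^{2^{O(\mathrm{tw}\log \mathrm{tw})}}\cdot n$. It drops to $2^{O(\mathrm{tw}\log\mathrm{tw})}\cdot n$ when $\mathcal F$ contains a subcubic planar graph [1].
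- In terms of $k$, Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi [8] proved fixed-parameter tractability, with a much larger dependence on $k$. A bound of the form $2^{\mathrm{poly}(k)}\cdot n^{O(1)}$ was obtained for inputs embedded in a fixed surface [10].

### 1.2 Irrelevant vertices and combing

The algorithms for minors repeatedly delete an *irrelevant* vertex from a flat wall, following Robertson and Seymour [16]. Topological minors raise two obstacles. First, a graph that excludes a topological minor may have large clique minors and no flat wall. Second, a branch vertex of a subdivision needs a prescribed degree, so it cannot simply be moved out of the way.

Golovach, Stamoulis, and Thilikos [9] showed that a linkage of bounded size can be *combed* in a planar annulus, so that it crosses the annulus along a few paths chosen in advance. After combing, the inside of the annulus meets the rest of the graph in a bounded number of vertices. This removes the second obstacle. We show that clique minors admit a local description of comparable strength, and that the two descriptions together give the bounds known for minors.

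### 1.3 Our results

Hidden constants in the next two theorems depend on $\mathcal F$.

**Theorem 1.** *For every $\mathcal F$, $\mathcal F$-TM-Deletion is solvable in time $2^{O(\mathrm{tw}\log\mathrm{tw})}\cdot n$.*

Under the Exponential Time Hypothesis, no $2^{o(\mathrm{tw}\log \mathrm{tw})}\cdot n^{O(1)}$ algorithm exists for $\mathcal F=\{K_5,K_{3,3}\}$ [15].

**Theorem 2.** *There is an absolute constant $c$ such that, for every $\mathcal F$, $\mathcal F$-TM-Deletion is solvable in time $2^{O(k^{c})}\cdot n^{c}$.*

Both algorithms are deterministic. They use constants that depend on $\mathcal F$ and that we do not estimate, and we do not optimize $c$.

**Representatives.** Both theorems use the following result.

**Theorem 3 (Informal).** *A subgraph that meets the rest of a graph in $t$ vertices can be replaced by a graph with $O_h(t)$ vertices and edges, without changing the topological minors on at most $h$ vertices. The replacement does not depend on the rest of the graph.*

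**Earlier ideas.** The analogue of Theorem 3 for minors, and its use in dynamic programming, come from [2]. Combing was applied to topological minors in [10] and, for the folio problem, by Cavallaro et al. [4]. From [10] we also take the plan of first clearing an area of solution vertices and then deleting a vertex there.

Our treatment of clique minors builds on [11, 12, 16]. It also uses the observation of Schirrmacher et al. [19] that disjoint paths are first-order definable in unbreakable graphs with a large clique minor. Splitting a boundary until it is unbreakable is a standard step for mimicking networks [5].

**Organization of the paper.** Section 2 outlines the proofs. Section 3 gives definitions, states Theorem 3 formally, and derives Theorem 1. Section 4 combs subdivisions in flat parts of a graph. Section 5 proves Theorem 3, and Section 6 proves Theorem 2.

## 2 Overview of the two main proofs

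### 2.1 Linear representatives

Consider a smallest possible replacement graph. We split it along separators of constant size as long as both sides have many boundary vertices. In each remaining part, every such separator cuts off only a constant number of vertices.

**Parts without a large clique minor.** By combing, every flat area of large constant width that avoids the boundary contains an irrelevant vertex. Hence the treewidth is $O(\sqrt t)$, and recursion on balanced separators gives size $O(t)$.

**Parts with a large clique minor.** Here few vertices have high degree. Whatever is glued to the boundary, the presence of $H$ is expressed by a first-order sentence of bounded quantifier rank. A part much larger than its boundary has many vertices with isomorphic surroundings. One of them can be avoided, and by locality they all behave alike.

### 2.2 Small solutions

We process the graph along separators of size $O(k)$. By Theorem 3, it suffices to keep $2^{O(k\log k)}$ partial solutions for each piece. If the central part of a piece has small treewidth, we use dynamic programming. If it holds a large clique minor, every solution must meet a given subdivision close to its branch vertices, and we branch. Otherwise we find a flat area, where combing yields a vertex that can be deleted.

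## 3 Preliminaries

### 3.1 Definitions

Graphs are finite and simple, and $\|G\|=|V(G)|+|E(G)|$. We fix $h\ge2$ and call a graph with at most $h$ vertices a *pattern*. Hidden constants may depend on $h$, but the degrees of polynomials do not. In the algorithms, $h$ is chosen so that all members of $\mathcal F$ are patterns.

**Separations.** A *separation* of $G$ is a pair $(X,Y)$ with $X\cup Y=V(G)$ and no edge between $X\setminus Y$ and $Y\setminus X$. Its *order* is $|X\cap Y|$.

A set $B$ is *$(q,p)$-unbreakable* if every separation of order at most $p$ has $|X\cap B|\le q$ or $|Y\cap B|\le q$. A graph is $(q,p)$-unbreakable if its vertex set is. A set $Q$ is *$\theta$-linked* if, whenever $|S|\le\theta$, some component of $G-S$ contains more than two thirds of $Q$.

A *clique model* $\mathcal K$ of order $r$ consists of $r$ disjoint, connected, pairwise adjacent *branch sets*. A separation $(X,Y)$ *points to* $\mathcal K$ if some branch set lies in $Y\setminus X$. In that case, so does every branch set that misses $X\cap Y$.

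**Models.** A *model* of $H$ is a subgraph $M$ that is a subdivision of $H$, together with the assignment of its *branch vertices* to the vertices of $H$. We write $Z(M)$ for the set of branch vertices and their neighbors in $M$. For a pattern, $|Z(M)|\le h^2$.

**Boundaried graphs.** A *boundaried graph* is a pair $(J,T)$ with $T\subseteq V(J)$. A *context* for it is a graph $K$ with $V(K)\cap V(J)=T$, where vertices outside $T$ may be renamed. The boundary of $J-S$ is $T\setminus S$.

For graphs with the same boundary, we write $J'\preceq J$ if
$$H\le J'\cup K\ \Longrightarrow\ H\le J\cup K$$
for every context $K$ and every pattern $H$. They are *equivalent*, written $J'\equiv J$, if also $J\preceq J'$. Both relations are preserved when the same context is glued to both graphs, and when the boundary is shrunk.

**Folios.** The *folio* of $(J,T)$ consists of the graphs $H'$ with $T\subseteq V(H')$ and $|V(H')\setminus T|\le h$ that have a model in $J$ in which each vertex of $T$ represents itself. These graphs are taken up to isomorphisms fixing $T$.

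**Observation 1.** *If $(J,T)$ and $(J',T)$ have the same folio, then $J-S\equiv J'-S$ for all $S\subseteq T$.*

*Proof.* Let $M$ be a model of a pattern in $(J-S)\cup K$. Take the part of $M$ in $J$ and declare all vertices of $T$ to be branch vertices, with the unused ones isolated. This is a model of a member of the folio. Exchange it for a model of the same member in $J'$. ∎

Thus there are finitely many equivalence classes for each boundary. Let $s(t)$ be the least integer such that every graph with at most $t$ boundary vertices is equivalent to some $J$ with $\|J\|\le s(t)$.

### 3.2 Known results

A *$\mu$-railed annulus* in a graph drawn in a closed annulus $\Delta$ has $\mu$ disjoint concentric cycles, of which the first and the last bound $\Delta$. It also has $\mu$ disjoint paths, the *rails*, each of which meets each cycle in a non-empty path. The following is the case $s=3$ of [9, Corollary 1].

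**Proposition 1 (Combing [9]).** *For every $\ell$ there is an odd $\mu\ge5$ with the following property. Let $G=G_{\rm in}\cup G_\Delta\cup G_{\rm out}$, where $G_\Delta$ is drawn in $\Delta$ and has a $\mu$-railed annulus. Suppose that $G_{\rm in}$ and $G_{\rm out}$ are disjoint and meet $G_\Delta$ only in its inner and its outer cycle, respectively. Then any at most $\ell$ disjoint paths with no end in $\Delta$ can be replaced by disjoint paths that join the same pairs and meet the closed annulus spanned by the three middle cycles only in the rails.*

**Proposition 2 ([16, (5.4)]).** *Let $Z\subseteq V(G)$, and let $\mathcal K$ be a clique model of order at least $3|Z|/2$. Suppose that no separation $(X,Y)$ of order less than $|Z|$ with $Z\subseteq X$ points to $\mathcal K$. Then any disjoint pairs in $Z$ can be joined by disjoint paths with no inner vertex in $Z$.*

**Proposition 3 ([11]).** *For fixed $h$ and $|T|$, the folio of $(J,T)$ can be computed in cubic time.*

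Models can then be found in polynomial time by deleting edges one at a time.

**Proposition 4.**

1. *A $K_r$-minor-free graph of treewidth $w$ contains a wall of height $\Omega_r(w)$ [7]. For planar graphs [17], such a wall can be found in polynomial time.*
2. *In time $2^{O(\theta)}n^{O(1)}$ one can find a tree decomposition of width $O(\theta)$ or a $\theta$-linked set of size $3\theta+3$, by the treewidth approximation of [16].*
3. *There is a polynomial $\theta(\rho)$ such that, given a $\theta(\rho)$-linked set $Q$, one can find in time $2^{\mathrm{poly}(|Q|)}n^{O(1)}$ a wall of height $\rho$ with the following property [20]. If $|S|<\rho$, then the rows that miss $S$ lie in the component of $G-S$ that contains more than two thirds of $Q$.*

**Proposition 5 ([6]).** *In time $2^{O(p\log p)}n^{O(1)}$ one can find a tree decomposition in which adjacent bags share at most $p$ vertices and every bag is $(p,p)$-unbreakable.*

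### 3.3 Main result and its first implications

**Theorem 4.** *For every $h$ there is an $\alpha$ such that $s(t)\le\alpha(t+1)$ for all $t$.*

The proof is in Section 5. Call $(J,T)$ *small* if $\|J\|\le\alpha(|T|+1)$.

**Corollary 1.** *For a boundary of size at most $t$, where $t\ge2$, there are $2^{O(t\log t)}$ small graphs, and hence at most that many classes. Whether $J'\preceq J$ can be decided in time $2^{O(t\log t)}n^3$. A negative answer comes with a pattern and a small context that witness it.*

*Proof.* A small graph is a list of $O(t)$ edges on $O(t)$ vertices. By Theorem 4, every context is equivalent to a small one. We try all small contexts and all patterns, using Proposition 3. ∎

*Proof of Theorem 1.* Compute a nice tree decomposition of width $t=O(\mathrm{tw})$ with $O(tn)$ nodes in time $2^{O(t)}n$ [3]. Let $x$ be a node with bag $T_x$, and let $G_x$ be the graph induced by the bags of its subtree. For each $S_0\subseteq T_x$ and each class with boundary $T_x\setminus S_0$, store the least size of a set $S$ with $S\cap T_x=S_0$ such that $G_x-S$ lies in that class.

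Each class is stored as a small member. A transition adds or forgets a vertex, or glues two graphs. The class of the result depends only on the classes of the inputs, so the transition can be performed on their small members. The result has $O(t)$ vertices, and Corollary 1 identifies its class in time $2^{O(t\log t)}$. At the root, take the best class that excludes all of $\mathcal F$. ∎

## 4 How to comb a model

### 4.1 Patches

We use flat walls through the following notion. A *patch* $\Pi$ of $G$ consists of:

- a set $A\subseteq V(G)$ of *apices*;
- a plane bipartite graph $\Lambda$ between *cells* and *ground vertices*, where each ground vertex is a vertex of $G-A$ adjacent to some cell, and each cell $c$ has a neighborhood $\partial c$ of size at most three;
- a connected subgraph $G_c$ of $G-A$ for each cell $c$, called its *flap*.

The *region* $U$ of $\Pi$ is the set of all vertices of flaps. We require:

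- **(P1)** The ground vertices in $G_c$ are those of $\partial c$. Distinct flaps are edge-disjoint and share only ground vertices.
- **(P2)** Any two vertices $x,y\in\partial c$ are joined in $G_c$ by a path $P^c_{xy}$ containing no other ground vertex.
- **(P3)** If an edge of $G-A$ lies in no flap, then each of its ends in $U$ is a ground vertex on the outer face of $\Lambda$.

The *width* of $\Pi$ is the treewidth of $\Lambda$. Any graph of which $\Pi$ is a patch is a *host* of $\Pi$. If $G$ is a host and the graph $K$ is disjoint from $U$, then $G\cup K$ is a host.

**Proposition 6 (Flat Wall Theorem [13]).** *There are a polynomial $g$ and a polynomial-time algorithm that, given $r$, $w$, and a wall of height $g(r)\cdot w$ in $G$, finds one of the following:*

- *a clique model of order $r$, each of whose branch sets meets at least $r$ rows of the wall;*
- *a patch of width at least $w$ with at most $g(r)$ apices.*

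The second outcome is stated in [13] as a flat subwall of $G-A$, whose height $\rho$ we may take to be a large constant times $w$. It comes with a rendition in a disk, which supplies flaps satisfying (P1) and (P3). Discard the components of flaps that contain no ground vertex. If a component of $G_c-\partial c$ has three neighbors in $\partial c$, then (P2) holds for $c$. Otherwise split $G_c$ into its $\partial c$-bridges. These have at most two attachments each, so they can be drawn side by side.

To bound the width, consider the unions of a row and a column of the subwall. Each such cross has four disjoint paths to the boundary of the disk, so it contains a ground vertex. The crosses project to pairwise intersecting connected subgraphs of $\Lambda$. A hitting set of size $b$ for the projections gives one of size $3b$ for the crosses. Hence the width is at least $\rho/3-1$.

**Subpatches.** We obtain a *subpatch* by keeping some of the cells, together with their neighbors and flaps. Condition (P3) is preserved if every discarded cell with a retained neighbor lies in the outer face of what is retained. In particular, we may discard one cell on the outer face, keep the cells strictly inside a cycle, or keep one component of $\Lambda$.

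**Lemma 1.** *There is an absolute constant $\kappa$ such that every patch of width at least $\kappa\lambda w$ has $\lambda^2$ subpatches of width at least $w$ whose regions are connected and pairwise disjoint. They can be found in polynomial time.*

*Proof.* Take a wall in $\Lambda$ by Proposition 4(1). After passing to a quarter of it, it is drawn inside its perimeter. Choose $\lambda^2$ subwalls whose perimeters bound disjoint closed disks. For each, keep the cells strictly inside the perimeter, and then the component containing the interior of the subwall. ∎

### 4.2 Combing inside a patch

The *anchors* of a model $M$ are the vertices at distance at most one in $M$ from a branch vertex or an apex. With at most $a$ apices, a model of a pattern has at most $h^2+3a$ anchors.

**Lemma 2.** *For all $h,a$ there is an $m=m(h,a)$ with the following property. Let $N,w\ge1$, and let $\Pi$ be a patch with at most $a$ apices and width at least $m(N+w)$. In polynomial time one can find subpatches $\Pi_0,\dots,\Pi_N$ with regions $D_0\supseteq\dots\supseteq D_N$, where $\Pi_N$ has width at least $w$. For each $i\in[N]$ one also finds, inside $R_i=D_{i-1}\setminus D_i$, a vertex $v_i$, a set $I_i$ of at most $m-a$ vertices, and a set $E_i$ of flap edges. Every host $G$ satisfies:*

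- *(a) Every edge of $G-A$ with an end in $D_0$ lies in a flap.*
- *(b) No path of $G-E_i-(A\cup I_i)$ joins $D_i$ to a vertex outside $D_{i-1}$.*
- *(c) Let $M$ be a model of a pattern $H$ in $G-S$. If $R_i$ contains no vertex of $S$ and no anchor of $M$, then $G-E_i-S-v_i$ contains a model of $H$ with the same branch vertices.*

*Proof.* Let $\mu$ be given by Proposition 1 for $\ell=h^2+a$. Take a wall of $\Lambda$ drawn inside its perimeter. Among its concentric layers, other than the outermost one, choose nested cycles $C_0,\dots,C_N$ with $\mu+2$ layers between consecutive ones. Let $\Pi_i$ consist of the cells strictly inside $C_i$. If $m$ is large enough, there is room for this and $\Pi_N$ has width at least $w$. Statement (a) follows from (P3).

Fix $i$. The middle $\mu$ layers between $C_{i-1}$ and $C_i$ span an annulus $\Delta$. Choose $\mu$ rails along columns of the wall, so that some ground vertex $v_i$ of the middle cycle lies on no rail. Let $\Delta'$ be the annulus spanned by the three middle cycles. Let $\mathcal C$ be the set of cells in $\Delta$. Because of the two spare layers, their flaps lie in $R_i$.

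Form $\widehat G$ from $G-A$ as follows. For each $c\in\mathcal C$, remove the edges and the non-ground vertices of $G_c$, and add $c$ as a vertex adjacent to $\partial c$. By planarity, (P1), and (P3), the graph $\widehat G$ has the form required in Proposition 1, with $G_\Delta=\Lambda\cap\Delta$. Let $\widehat G^-$ arise from $\widehat G$ by deleting the edges drawn in $\Delta'$ that are not on rails. The vertex $v_i$ is isolated in $\widehat G^-$.

Let $E_i$ consist of those edges of the flaps $G_c$, $c\in\mathcal C$, that lie on no path $P^c_{xy}$ with $xc,cy\in E(\widehat G^-)$. Each rail has exactly one subpath that joins the two boundary cycles of $\Delta'$ and is internally disjoint from them. Let $I_i$ contain one ground vertex from each of these subpaths.

A path of $G-A-E_i$ from $D_i$ to the outside of $D_{i-1}$ projects to a walk of $\widehat G^-$ through the same ground vertices. This walk crosses $\Delta'$ along a rail, so it meets $I_i$. This proves (b).

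For (c), delete the branch vertices and the apices from $M$. Let $L$ be the union of the non-trivial paths that remain. There are at most $\ell$ of them. Their ends are anchors, as are all vertices of $M$ outside $L$.

For $c\in\mathcal C$, the flap $G_c$ contains no end of $L$. Since $|\partial c|\le3$, the edges of $L$ in $G_c$, if there are any, form a single path between two vertices $x,y\in\partial c$. Replace this path by $xcy$. We obtain disjoint paths in $\widehat G$.

Delete $S$ and $V(M)\setminus V(L)$ from $\widehat G$. This does not affect $\Delta$. By Proposition 1, the paths can be rerouted inside $\widehat G^-$, avoiding the deleted vertices. Now replace each passage $xcy$ by $P^c_{xy}$. By (P1) and (P2), the resulting paths are disjoint and avoid $E_i$ and $v_i$. Substituting them for $L$ gives the required model. ∎

In the setting of Lemma 2, the *$i$-th inside* of a host $G$ is the subgraph $L_i$ of $G-E_i$ induced by $A\cup I_i$ and the components of $G-E_i-(A\cup I_i)$ that meet $D_i$. Its boundary is $A\cup I_i$ and has size at most $m$. The graph $G-E_i$ is the union of $L_i$ and a context. By (b),
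$$D_i\subseteq V(L_i)\subseteq D_{i-1}\cup A .$$

### 4.3 Wide patches have irrelevant vertices

**Lemma 3.** *For all $h,a$ there is a $w_0=w_0(h,a)$ with the following property. Let $\Pi$ be a patch of $G$ with region $U$, at most $a$ apices, and width at least $w_0$. In polynomial time one can find $v\in U$ such that*
$$H\le (G\cup K)-S\ \Longrightarrow\ H\le (G\cup K)-S-v$$
*for every pattern $H$, every graph $K$ disjoint from $U$, and every set $S$ disjoint from $U$.*

*Proof.* Apply Lemma 2 with $N=h^2+3a+1$ and a large constant $w$. For each $i\in[N]$ and each member of the folio of $L_i$, fix one model in $L_i$. Each of these has at most $h+m$ branch vertices. The total number of their anchors is bounded in terms of $h$ and $a$, independently of $w$.

By Lemma 1, for large $w$ there is a subpatch $\Pi'$ of $\Pi_N$, of width at least $2\,m(h+m,a)$, whose region contains none of these anchors. Apply Lemma 2 to $\Pi'$ with $h+m$ in place of $h$ and with $N=w=1$. Let $v$ be the vertex it provides. Every $L_i$ is a host of $\Pi'$, so by (c) each fixed model can be rerouted in $L_i-v$. Hence $L_i-v$ and $L_i$ have the same folio for every $i$.

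Now let $M$ be a model of $H$ in $(G\cup K)-S$. Some $R_i$ contains no anchor of $M$. By (c), $H\le (G\cup K)-E_i-S$. This graph is the union of $L_i-(S\cap A)$ and a context. By Observation 1, it still contains $H$ after $v$ is deleted. ∎

## 5 Representatives have linear size

### 5.1 Graphs without a large clique minor

**Lemma 4.** *For every $r$, each $K_r$-minor-free boundaried graph $(J,T)$ is equivalent to a graph of size $O_r(|T|+1)$.*

*Proof.* Let $t=|T|\ge1$. Suppose that the treewidth of $J$ is at least $C\sqrt t-1$, for a large constant $C=C(r,h)$. Propositions 4(1) and 6 and Lemma 1 give $t+1$ patches with disjoint regions, each with at most $g(r)$ apices and width at least $w_0(h,g(r))$. One region misses $T$, so Lemma 3 gives $v\notin T$ with $J-v\equiv J$.

We may therefore assume that the treewidth is less than $C\sqrt t-1$. Then $J$ has a separation $(X_1,X_2)$ of order at most $C\sqrt t$ such that each of $X_1\setminus X_2$ and $X_2\setminus X_1$ contains at most $2t/3$ vertices of $T$. Give $J[X_i]$ the boundary $(T\cap X_i)\cup(X_1\cap X_2)$, and let $t_i$ be its size. Both graphs are $K_r$-minor-free, and
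$$t/3\le t_i\le 2t/3+C\sqrt t,\qquad t\le t_1+t_2\le t+2C\sqrt t .$$

These bounds imply $\sqrt{t_1}+\sqrt{t_2}\ge\frac43\sqrt t$. So the function $\varphi(t)=t-6C\sqrt t$ satisfies $\varphi(t_1)+\varphi(t_2)\le\varphi(t)$.

Choose $t_0$ so that $\varphi(t)\ge1$ for $t\ge t_0/3$, and $t_1,t_2<t$ for $t>t_0$. By induction, for all $t\ge t_0/3$ there is an equivalent graph of size at most $s(t_0)\varphi(t)$. For $t\le t_0$ this holds by the definition of $s$. For larger $t$, replace the two sides separately. Boundaries smaller than $t_0/3$ need size at most $s(t_0)$. ∎

### 5.2 Graphs with a large clique minor

Let $\mathcal K$ be a clique model of order at least $3h^2$ in $G$. A *certificate* for a pattern $H$ is a separation $(X,Y)$ of order at most $h^2$ that points to $\mathcal K$ and satisfies:

- **(C1)** No separation $(X',Y')$ of smaller order with $X\subseteq X'$ points to $\mathcal K$.
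- **(C2)** $H$ is a topological minor of the graph obtained from $G[X]$ by adding some matching on $X\cap Y$.

**Lemma 5.** *If $H$ has a certificate, then $H\le G$. Conversely, let $M$ be a model of $H$. Among the separations $(X,Y)$ with $Z(M)\subseteq X$ that point to $\mathcal K$, each one of minimum order is a certificate.*

*Proof.* Given a certificate, at least $2h^2$ branch sets lie in $Y\setminus X$. By (C1), Proposition 2 applies to them and to $Z=X\cap Y$ in $G[Y]$. It turns the matching into disjoint paths.

For the converse, $(Z(M),V(G))$ points to $\mathcal K$, so the minimum order is at most $h^2$. Minimality gives (C1). The edges of $M$ with an end in $Y\setminus X$ are not incident with branch vertices. They therefore form disjoint paths with ends in $X\cap Y$. Replacing each path by an edge gives (C2). ∎

We also use Hanf's locality theorem [14, Chapter 4]. It says that two finite relational structures satisfy the same first-order sentences of quantifier rank $b$ if some bijection between them preserves the isomorphism type of the rooted ball of radius $3^b$ around every element. The radius does not depend on the signature.

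**Lemma 6.** *For every $q$ there is a constant $C$ with the following property. Let $(J,T)$ be $(q,h^2+1)$-unbreakable and have a clique model of order $q+5h^2$. Then $K_h\le J$, or $\|J\|\le C(|T|+1)$, or $J-v\equiv J$ for some $v\notin T$.*

*Proof.* Let $W$ be the set of vertices of degree at least $q$.

*Claim 1: If $|W|\ge h$, then $K_h\le J$.*

Take $x_1,\dots,x_h\in W$. Replace each $x_i$ by $h-1$ copies adjacent to $N(x_i)\setminus\{x_1,\dots,x_h\}$, and let $Z$ be the set of copies. Keep the branch sets that contain no $x_i$.

Suppose that a separation $(X,Y)$ of order less than $|Z|$, with $Z\subseteq X$, points to these branch sets. Some copy of some $x_i$ lies in $X\setminus Y$. Remove the copies and put $x_1,\dots,x_h$ on both sides. This gives a separation of $J$ of order less than $h^2$. One side contains $N[x_i]$ and the other contains more than $q$ branch sets, contrary to unbreakability.

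So Proposition 2 joins a copy of $x_i$ to a copy of $x_j$ for all $i<j$, by disjoint paths. These form a subdivision of $K_h$. ⋄

Call $(J',T)$ *admissible* if it is $(q,h^2)$-unbreakable and has a clique model of order $q+5h^2-1$. The graph $J-v$ is admissible for every $v\notin T$.

*Claim 2: For every context $K$ and pattern $H$, there is a first-order sentence of quantifier rank at most $2q+1$ that holds in an admissible $J'$ exactly when $H\le J'\cup K$. It uses adjacency and one unary predicate for each vertex of $T$.*

Consider a separation $(X,Y)$ of $J'\cup K$ of order at most $h^2$. More than $q$ branch sets lie strictly on one side, so the other side has at most $q$ vertices of $J'$. Thus $(X,Y)$ points to the clique model exactly when $|X\cap V(J')|\le q$.

Such a separation is specified by at most $q$ variables for $X\cap V(J')$, together with a choice from a finite list that depends on $K$. The choice records which variables lie in $X\cap Y$, and how $V(K)\setminus T$ is divided. That these data form a separation is expressed with one further quantifier.

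The order of the separation, the inclusion $X\subseteq X'$, and condition (C2) depend only on the finite choices and on the atomic relations among the variables. So the existence of a certificate is expressed with $q$ existential variables for $(X,Y)$, $q$ universal variables for $(X',Y')$, and one further quantifier. Lemma 5 completes the proof. ⋄

Assume now that $|W|<h$, so that $\|J\|\le(q+h)|V(J)|$. View $J-W$ as a structure with unary predicates for the vertices of $T$ and for adjacency to each vertex of $W$. Its degrees are less than $q$. Put $\rho=3^{2q+1}$.

Balls of radius $2\rho$ in this structure have bounded size and boundedly many isomorphism types. Hence, if $\|J\|>C(|T|+1)$ for a large $C$, there are vertices $v_0,\dots,v_q$ whose balls of radius $2\rho$ are pairwise disjoint, miss $T$, and are isomorphic as rooted structures.

*Claim 3: $J-v_0\equiv J-v_j$ for every $j$.*

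Let $j\neq0$, and let $\sigma$ be the isomorphism from the ball of $v_0$ to that of $v_j$. Map $J-W-v_0$ to $J-W-v_j$ by $\sigma$ within distance $\rho$ of $v_0$, by $\sigma^{-1}$ within distance $\rho$ of $v_j$, and by the identity elsewhere. This bijection preserves the types of balls of radius $\rho$.The sentence of Claim 2 can be rewritten as a sentence about these structures, with the same rank, by expanding each quantifier over the finitely many vertices of $W$. Hanf's theorem gives the claim. ⋄

Finally, let $M$ be a model of $H$ in $G=J\cup K$. Choose a certificate $(X,Y)$ as in Lemma 5 with $X$ maximal. Since $|X\cap V(J)|\le q$, some $v_j$ lies outside $X$. Discard the branch set containing $v_j$, if there is one.

We claim that $(X,Y\setminus\{v_j\})$ is a certificate in $G-v_j$. Indeed, if a separation violated (C1), adding $v_j$ to both of its sides would contradict the choice of $(X,Y)$. So $H\le(J-v_j)\cup K$, and by Claim 3, $H\le (J-v_0)\cup K$. As $H$ and $K$ were arbitrary, $J-v_0\equiv J$. ∎

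### 5.3 Proof of Theorem 4

Put $b=h^2+1$ and $q=s(3b)$. We show by induction that $s(t)\le\beta(t-2b)$ for all $t>2b$, where $\beta$ is a large constant. This implies the theorem.

Let $(J,T)$, with $2b<|T|\le t$, have minimum size in its class. For a separation $(X_1,X_2)$ of $J$, give $J[X_i]$ the boundary $(T\cap X_i)\cup(X_1\cap X_2)$, of size $t_i$. By minimality, $\|J[X_i]\|\le s(t_i)$.

Suppose that some separation of order at most $b$ has more than $2b$ vertices of $T$ in each of $X_1\setminus X_2$ and $X_2\setminus X_1$. Then $2b<t_i<t$ and $t_1+t_2\le t+2b$. Therefore
$$\|J\|\le\beta(t_1-2b)+\beta(t_2-2b)\le\beta(t-2b).$$

Otherwise every separation of order at most $b$ has a side with $t_i\le3b$. That side has at most $q$ vertices, so $J$ is $(q,b)$-unbreakable.

If $J$ has no clique model of order $q+5h^2$, Lemma 4 gives $\|J\|=O(t)$. If it has one, apply Lemma 6. Its third outcome contradicts minimality. In its first outcome, $J$ is equivalent to the disjoint union of $K_h$ and the isolated vertices $T$. So $\|J\|=O(t)$ in every case, with a constant independent of $\beta$. For large $\beta$ this is at most $\beta(t-2b)$. Graphs with $|T|\le 2b$ are covered by taking $\beta\ge s(2b)$. ∎

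## 6 Hitting topological minors with few vertices

We solve an annotated problem, in which the input includes a set $P$ of *deletable* vertices. Initially $P=V(G)$. A *deletion set* is a subset of $P$ of size at most $k$. A *solution* is a deletion set $S$ such that $G-S$ excludes all of $\mathcal F$. We put
$$p=k+h^2,\qquad q=3p+1,\qquad r=3p .$$

### 6.1 Complete families

Let $(J,T)$ be a boundaried graph with subgraphs $L_1,\dots,L_d$, called *layers*. The boundary of $L_i$ is $T\cap V(L_i)$. A family $\mathcal S$ of deletion sets of $J$ is *complete* if, for every deletion set $S$ of $J$, there is $S'\in\mathcal S$ such that
$$|S'|\le|S|,\qquad S'\cap T=S\cap T,\qquad L_i-S'\preceq L_i-S\ \text{ for all } i .$$
Unless stated otherwise, the only layer is $J$ itself.

A complete family can be *pruned*: keep one smallest member for each value of $S\cap T$ and each tuple of classes of the graphs $L_i-S$. By Corollary 1, when $|T|\le t$, at most $2^{O(dt\log t)}$ members remain.

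**Lemma 7.** *Let $(J,T)$ have $d=O(1)$ layers. Let $J$ be the union of $J[B]$ and graphs $J_1,J_2,\dots$ that are pairwise disjoint outside $B$, where $J_j$ has boundary $T_j=V(J_j)\cap B$ and the induced layers. Suppose that we are given a complete family for each $J_j$, and a tree decomposition of $J[B]$ of width $t$ in which $T$ and each $T_j$ lie in a bag. Then a pruned complete family for $(J,T)$ can be computed in time $2^{O(t\log t)}$ times a polynomial in the size of the input.*

*Proof.* Completeness is preserved when the boundary is shrunk. Next, suppose that two graphs meet only in vertices that belong to both boundaries. Take all unions of a member of one family and a member of the other that agree on the common vertices and have size at most $k$. These unions form a complete family for the union of the graphs, with the union of the boundaries, because $\preceq$ is preserved by gluing.

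For a graph induced by one bag, take all deletion sets. Now process the decomposition toward a bag containing $T$. Glue one graph at a time, and prune after each step. ∎

### 6.2 Branching in the presence of a clique minor

**Lemma 8.** *Let $(J,T)$ have a clique model $\mathcal K$ of order $r$, and let $T\subseteq B\subseteq V(J)$. Suppose that $|X\cap B|\le q$ for every separation $(X,Y)$ of $J$ of order at most $p$ that points to $\mathcal K$. Suppose that each component $C$ of $J-B$ comes with a complete family $\mathcal S_C$, of size $2^{O(p\log p)}$, for $J[C\cup N(C)]$ with boundary $N(C)$. If $|T|\le2p$, then a complete family for $(J,T)$ can be computed in time $2^{\mathrm{poly}(k)}n^{O(1)}$.*

*Proof.* Let $S_T\subseteq T$, let $K$ be a context for $J-S_T$, and let $M$ be a model of a pattern $H$ in $(J-S_T)\cup K$. Call a path of $M$ that represents an edge of $H$ *long* if it has more than $2q+2$ vertices in $B$.

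The *core* of $M$ consists of its branch vertices, its paths that are not long, and the two end segments of each long path that contain exactly $q+1$ vertices of $B$. The core contains $Z(M)$. It has $O(q)$ vertices in $B$ and meets $O(q)$ components of $J-B$.

*Claim: If a deletion set $S$ with $S\cap T=S_T$ misses the core, then $H\le (J-S)\cup K$.*

At least $3h^2$ branch sets miss $S$. In $(J-S)\cup K$, choose a separation $(X,Y)$ of minimum order that has $Z(M)\subseteq X$ and points to them. Its order is at most $h^2$, and it satisfies (C1). Restricting it to $J-S$ and adding $S$ to both sides shows that $|X\cap B|\le q$.

Therefore both end segments of each long path leave $X$. Cut each segment just before it first does so, and join the two cut points by a new edge. On the other paths, replace the excursions into $Y\setminus X$ by new edges, as in Lemma 5. Since $Z(M)\subseteq X$, the new edges form a matching on $X\cap Y$. So (C2) holds, and Lemma 5 applies. ⋄

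For each deletion set $S_T\subseteq T$ and each small graph $R$ with boundary $T\setminus S_T$, run the following search, starting from $S_0=S_T$. If $J-S_0\preceq R$, output $S_0$. Otherwise Corollary 1 gives $H$ and $K$ with $H\not\le R\cup K$, and a model $M$ of $H$ in $(J-S_0)\cup K$. Branch over all ways of strictly enlarging $S_0$ to a deletion set by one of the following steps:

- add a vertex of the core that lies in $B\setminus T$;
- add $Q\cap C$, where $C$ is a component met by the core and $Q\in\mathcal S_C$.

The search has depth at most $k$ and branching degree $2^{O(p\log p)}$.

To see that the outputs form a complete family, let $S$ be a deletion set. Replace its part in each $C\cup N(C)$ by the member of $\mathcal S_C$ given by completeness. This yields $S'$ with $|S'|\le|S|$, $S'\cap T=S\cap T$, and $J-S'\preceq J-S$.

Consider the search for $S_T=S\cap T$ and a small graph $R\equiv J-S$. Suppose that $S_0\subseteq S'$ and the search does not stop. Then $H\not\le(J-S')\cup K$, so by the claim $S'$ meets the core. The core misses $S_0$. Hence some branch enlarges $S_0$ within $S'$. The search therefore outputs some $S_0\subseteq S'$ with $J-S_0\preceq R$, as required. ∎

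### 6.3 A complete family or a patch

**Lemma 9.** *Given $w$ and $(J,T)$ with $|T|\le2p$, one can find in time $2^{\mathrm{poly}(k+w)}n^{O(1)}$ either a pruned complete family, or a patch of $J$ of width at least $w$, with at most $g(r)$ apices, whose region misses $T$.*

*Proof.* If $V(J)=T$, take all deletion sets. Otherwise pick $x\notin T$. In the decomposition of Proposition 5, choose a bag $B_0$ such that each component of $J-B_0$ contains at most half of $T\cup\{x\}$. Put $B=B_0\cup T\cup\{x\}$. Then $B$ is $(q,p)$-unbreakable in $J$, and each component $C$ of $J-B$ has at most $2p$ neighbors.

Recurse on each graph $J[C\cup N(C)]$ with boundary $N(C)$. There are $O(n)$ calls in total, since each call with $V(J)\ne T$ uses a new vertex $x$. A patch returned by a call has its region inside $C$. It is therefore a patch of $J$, and we return it. Assume that all calls return families.

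Put $w'=\kappa(2p+1)w$, $\rho=g(r)w'$, and $\theta=\theta(\rho)$. Let $J^*$ be $J[B]$ with each $N(C)$ made into a clique. Apply Proposition 4(2) to $J^*$ with parameter $2p\theta$. If it gives a tree decomposition, add $T$ to all bags and finish by Lemma 7.

Otherwise we obtain a set $Q\subseteq B$ of size $6p\theta+3$ that is $2p\theta$-linked in $J^*$. We claim that $Q$ is $\theta$-linked in $J$. Given $S\subseteq V(J)$ with $|S|\le\theta$, replace each of its vertices in a component $C$ by $N(C)$. The resulting set $S^*$ has size at most $2p\theta$. Each component of $J^*-S^*$ lies in a component of $J-S$, which proves the claim.

Apply Proposition 4(3) to $Q$, and then Proposition 6 to the wall obtained. If the outcome is a patch of width at least $w'$, Lemma 1 gives a subpatch of width at least $w$ whose region misses $T$.

Otherwise we have a clique model $\mathcal K$ of order $r$. Let $(X,Y)$ have order at most $p$ and point to $\mathcal K$. A branch set in $Y\setminus X$ meets $r>p$ rows, and so meets a row that misses $X\cap Y$. Hence $Y$ contains more than two thirds of $Q$, which is more than $q$ vertices of $B$. By unbreakability, $|X\cap B|\le q$. We finish by Lemma 8 and prune. ∎

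### 6.4 Reducing a patch

**Lemma 10.** *Suppose that $G$ has a patch with apex set $A$ and width at least $\kappa(|A|+k+1)w$. In polynomial time one can either find a patch of width at least $w$ with fewer than $h$ apices, whose region lies in the original region, or conclude that every solution meets $A$.*

*Proof.* Lemma 1 gives more than $|A|^2+k$ subpatches with disjoint connected regions. If one region has fewer than $h$ neighbors in $A$, keep only these neighbors as apices and return that subpatch.

Otherwise let $S$ be a deletion set disjoint from $A$. It misses more than $|A|^2$ of the regions. Go through these regions, and assign to each a pair of its neighbors in $A$ that has not been assigned before. This must fail for some region. Then all pairs among $h$ of its neighbors are assigned to distinct regions, which gives $K_h\le G-S$. So $S$ is not a solution. ∎

For a cell $c$ of a patch, let $J_c$ consist of $G_c$, the apices, and the edges between the apices and $V(G_c)\setminus\partial c$. Its boundary is $\partial c\cup A$. Every edge of $G$ incident with $V(G_c)\setminus \partial c$ lies in $J_c$.

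**Lemma 11.** *There is a $w_1=O(k+1)$ with the following property. Suppose that we are given a patch of $G$ with fewer than $h$ apices and width at least $w_1$, a tree decomposition of $\Lambda$ of width $O(w_1)$, and a pruned complete family for every $J_c$. Then in time $2^{\mathrm{poly}(k)}n^{O(1)}$ one can find a vertex $v$ and a set $P'\subseteq P\setminus\{v\}$ such that $(G,P,k)$ has a solution if and only if $(G-v,P',k)$ has one.*

*Proof.* Put $d=h^2+3h+1$. Apply Lemma 2 with $a=h$, with $N=(k+1)d$, and with a value $w=O(k+1)$ fixed below. Divide $[N]$ into the blocks $\{jd+1,\dots,(j+1)d\}$ for $0\le j\le k$.

Fix a block $j$. Let $J$ be the union of all the graphs $J_c$ and the edges of $G$ that join an apex to an apex or a ground vertex. Its boundary is the union of $A$ and the sets $I_i$ of the block, which has constant size. Its layers are the insides $L_i$ of the block. These are subgraphs of $J$ by Lemma 2(a). Declare only $P\cap(D_{(j+1)d}\cup A)$ to be deletable.

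We apply Lemma 7, with $B$ consisting of the ground vertices and the apices. A suitable decomposition arises from that of $\Lambda$ by replacing each cell $c$ by $\partial c$ and adding the boundary to all bags. If $c$ is a cell of $\Pi_{(j+1)d}$, then $J_c$ lies in every layer, and we use its given family. For any other cell, only boundary vertices of $J_c$ are deletable, and we list all deletion sets. We obtain a complete family $\mathcal S_j$ of constant size.

The members of $\mathcal S_0,\dots,\mathcal S_k$ contain $O((k+1)^2)$ vertices in total. By Lemma 1, for a suitable $w=O(k+1)$ there is a subpatch of $\Pi_N$, of width at least $w_0(h,h)$, whose region $U_*$ contains none of them. Let $v\in U_*$ be given by Lemma 3, and put $P'=P\setminus U_*$.

*Claim: If $(G,P,k)$ has a solution, then it has one that misses $U_*$.*

Let $S$ be a solution. For some block $j$, the set $S$ misses $D_{jd}\setminus D_{(j+1)d}$. Put $S_{\rm in}=S\cap(D_{(j+1)d}\cup A)$ and $S_{\rm out}=S\setminus S_{\rm in}$. Then $S_{\rm out}$ misses $D_{jd}\cup A$, and so misses every layer of the block.

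Take $S'\in\mathcal S_j$ corresponding to $S_{\rm in}$ by completeness, and put $S^*=S'\cup S_{\rm out}$. This is a deletion set, and it misses $U_*$.

Suppose that $G-S^*$ contains a model $M$ of some $H\in\mathcal F$. Since $M$ has fewer than $d$ anchors, some $R_i$ of the block contains none. This $R_i$ also misses $S^*$. By Lemma 2(c), $H\le G-E_i-S^*$.

Now $G-E_i-S^*$ is the union of $L_i-S'$ and a context $K$. The graph $G-E_i-S$ is the union of $L_i-S_{\rm in}$ and the same context. Since $L_i-S'\preceq L_i-S_{\rm in}$, we get $H\le G-S$, a contradiction. ⋄

So $P$ may be replaced by $P'$. By Lemma 3, a subset of $P'$ is a solution in $G$ if and only if it is a solution in $G-v$. ∎

### 6.5 Proof of Theorem 2

Put $w_2=\kappa(g(r)+k+1)w_1$. Run Lemma 9 on $(G,\emptyset)$ with $w=w_2$. If it returns a complete family, then the instance has a solution exactly when some member of the family is one. We test this by Proposition 3.

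Otherwise we have a patch, and we proceed as follows.

1. Apply Lemma 10 with $w=w_1$. If every solution meets $A$, branch on deleting a vertex of $A\cap P$, decrease $k$ by one, and start again. If $k=0$ or $A\cap P=\emptyset$, this branch has no solution.
2. Otherwise we have a patch with fewer than $h$ apices and width at least $w_1$. Discard cells on the outer face one at a time, until the algorithm of [3] returns a decomposition of $\Lambda$ of width at most $5w_1+4$. That algorithm fails only when the treewidth exceeds $w_1$, and each discarded cell lowers the treewidth by at most one. So the width is still at least $w_1$.
3. Run Lemma 9 with $w=w_2$ on each $J_c$, whose boundary has size at most $h+2\le2p$. If some call returns a patch, its region lies in $V(G_c)\setminus\partial c$. It is then a patch of $G$ with a strictly smaller region, and we return to Step 1 with it.
4. Otherwise we have a complete family for every $J_c$. Apply Lemma 11, delete the vertex it provides, update $P$, and start again.

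Step 3 returns to Step 1 at most $n$ times between two deletions. Along any branch there are at most $n$ deletions. The branching in Step 1 has degree at most $g(r)$ and depth at most $k$.

Each step takes time $2^{\mathrm{poly}(k)}n^{O(1)}$. The degrees of all these polynomials are absolute, since $h$ affects only multiplicative constants. The total running time is therefore $2^{O(k^c)}\cdot n^c$ for an absolute constant $c$. ∎
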